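\documentclass[oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide,enumerate,hyperref}

\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\rb}{\overline{r}}
\newcommand{\rhob}{\overline{\rho}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Irreducibility of Automorphic Galois Representations at Almost All Primes without Polarization}
\author{Claude}
\date{Autonomous unpublished manuscript}

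\begin{abstract}
Let $\pi$ be a regular algebraic cuspidal automorphic representation of $\GL_n$ over a totally real or CM field, with no self-duality assumed. Suppose that the projective monodromy group of its compatible system $\{\rho_\lambda\}_\lambda$ is connected. We prove that $\rho_\lambda$ and its reduction are irreducible for all but finitely many $\lambda$. There is no restriction on $n$, on the weight or on the ramification. The proof shows that every constituent of the reduction comes from the cohomology of a general linear group of bounded level and weight. As applications, we obtain Larsen's maximality statement for these systems at all large primes, and we realize $G_2(\mathbb{F}_\ell)^m$, $m\le 11$, as a Galois group over $\mathbb{Q}$ unramified outside $\ell$ for all large $\ell$.
\end{abstract}

\maketitle

\section{Introduction}

Cuspidality on the automorphic side of the Langlands correspondence should be mirrored by irreducibility on the Galois side. Let $K$ be a totally real or CM field, and let $\pi$ be a regular algebraic cuspidal automorphic representation of $\GL_n(\mathbb{A}_K)$. Harris, Lan, Taylor and Thorne \cite{HLTT16} and Scholze \cite{Sc15} constructed from $\pi$ an $E$-rational compatible system of semisimple representations
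$$\{\rho_\lambda:\Gal_K\to\GL_n(\overline{E}_\lambda)\}_\lambda .$$
One expects $\rho_\lambda$ to be irreducible for all $\lambda$, and its semisimple reduction $\rhob_\lambda$ to be irreducible for all but finitely many $\lambda$.

Ribet \cite{Ri77,Ri85} proved both statements for modular forms. Most later work assumes that $\pi$ is polarized. Under that assumption Hui \cite{Hu23}, following Calegari and Gee \cite{CG13} and Xia \cite{Xi19}, showed that almost all $\rho_\lambda$ are irreducible when $n\le6$. In higher dimension the results hold on sets of primes of positive density (Patrikis and Taylor \cite{PT15}), or of density one under conditions on the weight (Barnet-Lamb, Gee, Geraghty and Taylor \cite{BLGGT14}) or on $n$ (Feng and Whitmore \cite{FW25}). Dai \cite{Dai26} recently added the monodromy type $G_2$ to the density-one results, and his paper is our starting point. Without polarization, B\"ockle and Hui \cite{BH25} treated $n=3$ over totally real fields, and Shavali \cite{Sha26} studied $n=4$. The passage from $\rho_\lambda$ to $\rhob_\lambda$ is known on a set of density one by Patrikis, Snowden and Wiles \cite{PSW18}, and at almost all primes in type $A$ by Hui \cite{Hu23}.

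Two difficulties stand out. Chebotarev arguments cannot prevent the image from falling into a subgroup of equal rank, such as $\mathrm{SL}_3\subset G_2$ or $\mathrm{Sp}_{2a}\times\mathrm{Sp}_{2b}\subset\mathrm{Sp}_{2a+2b}$, at infinitely many primes. Potential automorphy of the constituents of $\rhob_\lambda$ does not prevent it either, because the field over which they become automorphic varies with $\lambda$. We show that the constituents are automorphic over a fixed field, and deduce the following.

\begin{thm}\label{main}
Let $K$ be totally real or CM, and let $\pi$ be a regular algebraic cuspidal automorphic representation of $\GL_n(\mathbb{A}_K)$. Suppose that the Zariski closure of the image of $\rho_\lambda$ in $\mathrm{PGL}_n$ is connected for some $\lambda$. Let $K'/K$ be a finite extension. Then $\rhob_\lambda|_{\Gal_{K'}}$ is irreducible for all but finitely many $\lambda$. In particular $\rho_\lambda$ is irreducible for all but finitely many $\lambda$.
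\end{thm}

By a theorem of Serre the hypothesis does not depend on $\lambda$. Its role is to supply enough Taylor--Wiles primes (Lemma \ref{big}), and we have not removed it. Nor do we show that the finite set of possible exceptions to the irreducibility of $\rho_\lambda$ is empty. In the following case the hypothesis is automatic.

\begin{cor}\label{semistable}
Let $\pi$ be a regular algebraic cuspidal automorphic representation of $\GL_n(\mathbb{A}_{\mathbb{Q}})$ with an Iwahori-fixed vector at every prime. Then $\rho_\lambda$ and $\rhob_\lambda$ are irreducible for all but finitely many $\lambda$.
\end{cor}

The proof has three steps. First we twist $\rhob_\lambda$ by a character whose weights are not pure, and place the resulting torsion class in the middle cohomology of $U(n,n)$. This is the degree shifting of \cite{ACC23}. It gives a cusp form whose residual representation is a sum of terms $\tau_i\oplus\tau_{-i}$, where $\tau_i$ is a twisted constituent of $\rhob_\lambda$ and $\tau_{-i}$ is its conjugate dual. Next we show that each $\tau_i\oplus\tau_{-i}$ is automorphic by itself: otherwise Poincar\'e duality on a compact Shimura variety would produce a self-dual lattice where none exists. Finally we show that $\tau_i\oplus\tau_{-i}$ occurs in the boundary cohomology of a quasi-split unitary group: otherwise a certain cone would carry too many Cohen--Macaulay modules. This makes $\tau_i$ automorphic.

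The last two steps rest on a description of the patched deformation ring of a reducible residual representation, which turns out to be cut out by universal equations (Proposition \ref{structure}). Moving towards an irreducible point of characteristic $\ell$ is an idea of Skinner and Wiles \cite{SW99}, developed in higher rank by Thorne \cite{Th15}. Taylor--Wiles primes are used in the residually reducible case of rank two by Dotto and Thorne \cite{DT26}. Self-duality of patched modules was exploited by Manning \cite{Ma21}. That only a bounded range of modules of covariants is Cohen--Macaulay goes back to Stanley and Van den Bergh \cite{VdB91}.

Theorem \ref{main} supplies the missing condition in the criterion of Hui and Larsen \cite{HL20}. Let $\Gamma_\ell$ be the image of $\rho_\ell=\bigoplus_{\lambda|\ell}\rho_\lambda$, regarded as a representation over $\mathbb{Q}_\ell$, and let $\mathbf{H}_\ell$ be its Zariski closure. Let $\mathbf{H}_\ell^{\mathrm{sc}}$ be the simply connected cover of the semisimple quotient of $\mathbf{H}_\ell^\circ$, and let $\Gamma_\ell^{\mathrm{sc}}\subseteq\mathbf{H}_\ell^{\mathrm{sc}}(\mathbb{Q}_\ell)$ be the preimage of the image of $\Gamma_\ell\cap\mathbf{H}_\ell^\circ$. Larsen \cite{La95} proved the next statement for a set of primes of density one.

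\begin{cor}\label{larsen}
For $\pi$ as in Theorem \ref{main} and all large $\ell$, the group $\Gamma_\ell^{\mathrm{sc}}$ is a hyperspecial maximal compact subgroup of $\mathbf{H}_\ell^{\mathrm{sc}}(\mathbb{Q}_\ell)$.
\end{cor}

In the same way, the inverse Galois result of \cite{Dai26} extends from a set of density one to all large primes.

\begin{cor}\label{inverse}
For all large $\ell$ and $1\le m\le11$, the group $G_2(\mathbb{F}_\ell)^m$ is the Galois group of an extension of $\mathbb{Q}$ unramified at all finite primes other than $\ell$.
\end{cor}

Section 2 collects the results that we quote. Section 3 constructs the cusp form on $U(n,n)$, and Section 4 describes the deformation rings. The main theorem is proved in Section 5, and the corollaries in Section 6.

\section{Preliminaries}

\subsection{Compatible systems}

We may assume $n\ge2$. A self-twist of $\pi$ would force the trace of $\rho_\lambda$ to vanish on a coset of an open subgroup, which the connectedness hypothesis forbids. So solvable base change \cite{AC89} preserves cuspidality, and it also preserves the hypothesis. We may therefore replace $K$ by a CM field $F$ such that:
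\begin{itemize}
\item $d=[F^+:\mathbb{Q}]$ is divisible by $8$, and $F$ contains an imaginary quadratic field $F_0$;
\item every place of $F^+$ above a rational prime ramified in $F$ splits in $F$;
\item $\pi$ has Iwahori-fixed vectors everywhere, and is unramified outside the set $\Sigma$ of places above finitely many primes that split in $F_0$.
\end{itemize}
By \cite{Va24}, inertia at places not above $\ell$ then acts unipotently in $\rho_\lambda$. By \cite{JS81}, the Frobenius eigenvalues at $v\notin\Sigma$, in the unitary normalization, satisfy
\begin{equation}\label{JS}
q_v^{-1/2}<|\alpha|<q_v^{1/2}.
\end{equation}
We fix a prime $q_0$ that splits completely in $F$ and does not lie below $\Sigma$.

The words \emph{large} and \emph{bounded} refer to constants that depend only on $\pi$ and $K'$. Two remarks are used often. For large $\ell$, a congruence modulo $\lambda$ between algebraic numbers from a fixed finite set is an equality. Also, a product of fundamental characters with bounded exponents determines its exponents. We write $\cO$ for the integers of a sufficiently big $\ell$-adic coefficient field, $\varpi$ for a uniformizer, $k$ for the residue field, $\varepsilon$ for the cyclotomic character and $c$ for complex conjugation.

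\subsection{Algebraic envelope}

After enlarging $E$, each member of a compatible system is defined over $E_\lambda$ \cite[Theorem 1.3]{BH26}, so we may restrict scalars to $\mathbb{Q}_\ell$.

\begin{thm}[{\cite[Theorem 3.1 and \S3]{Hu23}, \cite{Hu15}}]\label{envelope}
Let $\{r_\ell\}_\ell$ be a semisimple $\mathbb{Q}$-rational compatible system of $F$. Suppose that the reductions have bounded tame inertia weights above $\ell$ and unipotent inertia elsewhere. Then there are a finite Galois extension $L/F$ and, for large $\ell$, connected reductive groups $\underline{G}_\ell$ over $\mathbb{F}_\ell$, acting semisimply with bounded formal characters, such that $\rb_\ell(\Gal_L)$ is a subgroup of bounded index in $\underline{G}_\ell(\mathbb{F}_\ell)$. The derived group of $\underline{G}_\ell$ is the Nori group of the image of $\rb_\ell$. Its rank is the semisimple rank of the monodromy group of $r_\ell$.
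\end{thm}

The field $L$ may be replaced by any fixed larger Galois extension.

\subsection{Unitary groups}

For even $N$ we use three unitary groups in $N$ variables for $F/F^+$, all quasi-split at the finite places. Let $(p_v,N-p_v)$ be the signature at a real place $v$. The \emph{definite} group has all $p_v=0$. The \emph{compact} group has $p_v=1$ at two places and $p_v=0$ elsewhere. The \emph{quasi-split} group has all $p_v=N/2$. Levels are hyperspecial at inert places and above $\ell q_0$. Coefficients are lattices in algebraic representations of bounded weight, possibly twisted by a finite order character of the level. As $\ell$ is large and unramified, the arithmetic groups have no $\ell$-torsion, and we need not assume neatness.

A residual representation, or the corresponding maximal ideal $\fm$ of a Hecke algebra, is \emph{generic} if it is unramified above $q_0$ and no two Frobenius eigenvalues at such a place have ratio $q_0$. We use the following results.

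\begin{enumerate}
\item[(U1)] (\cite{Lab11,Sh14,Mo15}, \cite[Theorem 2.1.1]{BLGGT14}.) A discrete cohomological representation with generic reduction has as base change an isobaric sum of conjugate self-dual cuspidal representations. Its Galois representation is polarized and totally odd, is crystalline above $\ell$ with the expected weights, and satisfies local-global compatibility. Conversely, a regular algebraic conjugate self-dual cuspidal representation unramified at inert places descends to each of the three groups, with multiplicity one for each member of the discrete series packet.
\item[(U2)] (\cite{CS17,CS24}, \cite[Theorems 1.3 and 1.4]{Ko21}.) For generic $\fm$, the cohomology modulo $\varpi$ localized at $\fm$ vanishes below the middle degree, and the compactly supported cohomology vanishes above it.
\item[(U3)] (\cite{We00}, \cite[Appendix]{Ne18}.) Suppose that the level is hyperspecial except above primes split in $F_0$, and extend it to the similitude group with multipliers $\widehat{\mathbb{Z}}^\times$. The locally symmetric space is then a PEL Shimura variety over the Galois closure $\widetilde F$ of $F$. Choose embeddings of $F$ above the real places $v$ that agree on $F_0$. For a representation $r$ of $\Gal_F$, let $r^v$ be the corresponding conjugates, restricted to $\Gal_{\widetilde F}$, and put
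$$\cR(r)=\bigotimes_v\wedge^{p_v}r^v .$$
By the congruence relation at totally split primes and the Chebotarev theorem, each $\gamma\in\Gal_{\widetilde F}$ acts on the $r$-part of the rational cohomology as a root of the characteristic polynomial of $\nu(\gamma)\cR(r)(\gamma)$. Here $\nu$ is a character coming from the centre.
\end{enumerate}
The values of $\nu^2$ are products of scalars, Hecke operators and diamond operators. We include the reduction of $\nu$ in $\fm$, so that $\nu$ takes values in the localized Hecke algebra.

\section{From $\GL_n$ to Unitary Groups}

Write $\rhob=\rhob_\lambda=\sigma_1\oplus\dots\oplus\sigma_h$ with $\sigma_i$ absolutely irreducible. For a character $\psi:\Gal_F\to k^\times$ and $I\subseteq\{1,\dots,h\}$, put
$$\tau_i=\sigma_i\otimes\psi,\qquad \tau_{-i}=\tau_i^{c\vee}\otimes\overline\varepsilon^{1-2n},\qquad \rb_I=\bigoplus_{i\in I}(\tau_i\oplus\tau_{-i}),\qquad \rb=\rb_{\{1,\dots,h\}}.$$

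\begin{prop}\label{cusp}
For large $\ell$ there is a character $\psi$ with the following properties.
\begin{enumerate}[(i)]
\item Away from $\ell$, it is ramified exactly at a nonempty set $\Sigma_\psi$ of degree one places outside $\Sigma$ with distinct residue characteristics. Its order on each of their inertia groups exceeds $n^2+1$. The representation $\rb$ is generic.
\item The representation $\rb$ is Fontaine--Laffaille with distinct bounded weights, and $\psi$ has bounded weights. Above half of the real places every weight of $\rhob\otimes\psi$ exceeds every weight of $\bigoplus_{i>0}\tau_{-i}$. Above the other half the opposite holds.
\item The representation $\rb$ is the reduction of the Galois representation of a discrete cohomological representation of $U(n,n)$, unramified above $\ell q_0$, with these weights.
\end{enumerate}
\end{prop}

\begin{proof}
Choose signs $\delta_v$ at the real places, half of them positive. Let $b$ be a bounded integer, big compared with the weight of $\pi$. We ask that $\psi$ have weight $\delta_vb$ at both embeddings above $v$. By \eqref{JS} we can also prescribe unramified values above $q_0$ that make $\rb$ generic. These data define a finite order character of the group $\mathcal{U}$ of $q_0$-units. By Chevalley's theorem it factors through the residue fields of a finite set $\Sigma_\psi$ of degree one places. We may take these places to split in $F(\zeta_M,\mathcal{U}^{1/M})$ for a big auxiliary prime $M$, and multiply by a character of order $M$ at each of them. Class field theory then gives $\psi$ satisfying (i).

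Let $Y$ be the locally symmetric space of $\GL_n/F$ with Iwahori level at $\Sigma$, and $\mathcal{V}$ the coefficient system of $\pi$. For large $\ell$ the cohomology of $Y$ and of its boundary is torsion free, and no other eigensystem in them is congruent to that of $\pi$. Hence, after localization, $H_c^*(Y,\mathcal{V}/\varpi)=H^*(Y,\mathcal{V}/\varpi)$, with Poincar\'e polynomial a positive multiple of
$$X^{n(n-1)d/2}(1+X)^{nd-1}.$$
Twist $\mathcal{V}$ by the algebraic character of $\det$ with the weights of $\psi$, and by the Teichm\"uller lift of $\psi\circ\det$ at $\Sigma_\psi$. Call the result $\mathcal{V}'$. Multiplication by $\psi\circ\det$ identifies $\mathcal{V}/\varpi$ with $\mathcal{V}'/\varpi$ and twists eigensystems by $\psi$. The rational cohomology of $\mathcal{V}'$ vanishes, because the central units act through a character of infinite order. So the numbers of generators of the localized groups $H^j(Y,\mathcal{V}')$ are the coefficients of a positive multiple of $X^{n(n-1)d/2+1}(1+X)^{nd-2}$. In particular the group in degree $n^2d/2$ is nonzero.

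The Siegel stratum of the Borel--Serre boundary of $U(n,n)$ contains a torus bundle over $Y$. We take Iwahori level at $\Sigma$, and at $\Sigma_\psi$ the Siegel parahoric with the character above. The cohomology of the fibre is computed by $\bigotimes_v(\wedge^\bullet\mathfrak{n}_v^*\otimes V_v)$, where $\mathfrak{n}_v$ is the nilradical, of dimension $n^2$, and $\bigotimes V_v$ is the coefficient representation. In each factor the two extreme weights of the centre of the Levi subgroup occur only on $H^0(\mathfrak{n}_v,V_v)$ and $H^{n^2}(\mathfrak{n}_v,V_v)$. As $b$ is big, we can choose $V_v$ so that one of these, according to $\delta_v$, is the factor of $\mathcal{V}'$ at $v$. The action of $(\cO_F/\ell)^\times$ splits off this summand, which lies in degree $n^2d/2$; compare \cite[\S4.2]{ACC23}.

The stratum is open in the boundary, and $H^*_c=H^*$ on our summand. So the summand survives in the boundary cohomology, which is therefore nonzero at $\rb$ in the middle degree $n^2d$. By (U2) the middle cohomology of $U(n,n)$ is torsion free and maps onto it. Thus $\rb$ lifts to an eigensystem in characteristic zero.

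Suppose that this eigensystem is not discrete. By \cite{Fr98}, its Galois representation has a summand $r'$ attached to a regular algebraic cuspidal representation of some $\GL_j$. By regularity and the purity lemma \cite{Cl90}, the weight of $r'$ differs from $2n-1$ by a bounded integer $w\ne0$. Write $\rb'=\bigoplus_{i\in I}\tau_i\oplus\bigoplus_{i\in J}\tau_{-i}$, let $n_I,n_J$ be the dimensions of the two sums, and put $D=\prod_I\det\sigma_i/\prod_J\det\sigma_i$. The character $\det r'\det r'^c$ is a power of $\varepsilon$ on inertia above $\ell$, so there
$$DD^c(\psi\psi^c)^{n_I-n_J}=\overline\varepsilon^{\,(n_I-n_J)(1-2n)-jw}.$$
If $n_I=n_J$, then $DD^c\overline\varepsilon^{jw}$ is everywhere unramified. Its value at a fixed principal prime is then $1$, which contradicts \eqref{JS} for large $\ell$. If $n_I\ne n_J$, the relation holds for at most one value of $b$, because the signs $\delta_v$ are not constant. So among any $4^n+1$ values of $b$ there is one for which (iii) holds.

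For such a $b$, (U1) shows that $\rb$ is Fontaine--Laffaille with distinct weights, and so $\rhob$ has bounded weights. Repeating the argument with values of $b$ that are big compared with this bound gives (ii).
\end{proof}

We fix $\psi$. An element of $\Gal_F$ is \emph{regular} if its eigenvalues on $\rb$ are distinct. By Proposition \ref{cusp}(ii), Theorem \ref{envelope} applies to $\{\rho_\lambda\oplus\rho_\lambda^c\oplus\varepsilon\}_\lambda$. We take the field $L$ to contain $K'$.

\begin{lem}\label{big}
For large $\ell$, each $\sigma_i$ is irreducible on $\Gal_L$, and the regular elements of $\Gal_{F(\zeta_\ell)}$ span $\bigoplus_{i}\bigl(\End(\tau_i)\oplus\End(\tau_{-i})\bigr)$.
\end{lem}

\begin{proof}
Let $\underline{G}_1$ be the identity component of the kernel of $\varepsilon$ on $\underline{G}_\ell$. Its weights on $\rhob$ are distinct. Indeed, otherwise two weights of $\underline{G}_\ell$ satisfy $(\chi/\chi')^a=\varepsilon^{a'}$ with $a\ge1$ and $a,a'$ bounded. Evaluating on tame inertia, where the Fontaine--Laffaille weights are distinct, shows that $a'/a$ is a nonzero integer. Evaluating on a fixed Frobenius element of $\Gal_L$ then contradicts \eqref{JS}. The same holds for $\rhob^c$.

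So $\underline{G}_1$ and $\underline{G}_\ell$ have the same irreducible summands in $\rhob$, each with multiplicity one. By the Lang--Weil estimate, a polynomial of bounded degree that vanishes on a subgroup of bounded index of $\underline{G}_1(\mathbb{F}_\ell)$ vanishes on $\underline{G}_1$. Apply this to a linear form times the discriminants on $\rhob$ and $\rhob^c$. It follows that the elements of $\Gal_{L(\zeta_\ell)}$ with distinct eigenvalues on $\rhob$ and on $\rhob^c$ span the product of the endomorphism algebras of the summands of $\rhob$, and likewise for $\rhob^c$.

The group $\Gal(L/F)$ permutes these summands. An element that permutes them nontrivially has two eigenvalues whose ratio is a root of unity of order between $2$ and $n$. By the connectedness hypothesis, every class in $\Gal(L/F)$ contains a Frobenius element with no such ratio in characteristic zero, and hence none modulo large $\lambda$. So the summands are the $\sigma_i$.

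Finally, inertia at a place of $\Sigma_\psi$ acts on the two halves of $\rb$ by $(\zeta,1)$, where $\zeta$ takes more than $n^2+1$ values. If $\gamma$ has distinct eigenvalues on each half, at least two of the elements $\gamma\cdot(\zeta,1)$ are regular. This separates the two halves.
\end{proof}

\begin{defn}
A CM extension $F'/F$ is \emph{admissible} if it is a tower of cyclic extensions, is linearly disjoint from the field cut out by $\rb\oplus\overline\varepsilon$, is unramified above $\ell$, and is totally split above $q_0$. An \emph{automorphic lift} of $\rb_I$ over $F'$ is a lift with the weights of $\rb_I$ and multiplier $\varepsilon^{1-2n}$ which, up to a Tate twist, is attached to a regular algebraic conjugate self-dual cuspidal representation unramified above $\ell q_0$. The set $I$ is \emph{automorphic} if such a lift exists over some admissible extension.
\end{defn}

By Proposition \ref{cusp} and (U1), $\{1,\dots,h\}$ is a disjoint union of automorphic sets. Admissible extensions exist with prescribed completions at finitely many other places and disjoint from any given number field \cite[Lemma 4.1.2]{CHT08}. We tacitly add a quadratic extension to keep the splitting condition of Section 2.1. Proposition \ref{cusp}(ii) and the spanning statement of Lemma \ref{big} persist over admissible extensions.

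\section{Deformation Rings}

In this section we fix $I$, and $F$ may be replaced by an admissible extension. Put $N=\dim\rb_I$. We give $\rb_I$ the symmetric polarization that pairs $\tau_i$ with $\tau_{-i}$. Then $\Gal_{F^+}$ acts on $\fg=\End(\rb_I)$, with $c$ acting by minus the adjoint. The centralizer is the torus $S=\mathbb{G}_m^I$, which acts on $\tau_i$ by a character $e_i$, with $e_{-i}=-e_i$. Its nonzero weights $e_i-e_j$ on $\fg$ are called \emph{roots}.

\subsection{The versal ring}

Let $T$ be a finite set of split places of $F^+$ at which $\rb_I$ is trivial and $q_v\equiv1\bmod\ell$. At $v\in T$ we use Taylor's ring of lifts on which inertia has eigenvalues $\chi_{v,1},\dots,\chi_{v,N}$. These characters have order dividing $\ell$, and are either all trivial or pairwise distinct. Let $\Lambda$ be the completed tensor product of these rings, so $\Lambda=\cO$ if $T$ is empty. By \cite[Proposition 3.1]{Ta08}, its components are geometrically irreducible, of characteristic zero and of dimension $1+N^2|T|$, and $\Lambda/\varpi$ does not depend on the characters. For distinct characters there is one component. For trivial characters each generic point of $\Lambda/\varpi$ lies on only one component.

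We consider polarized lifts with multiplier $\varepsilon^{1-2n}$ that satisfy these conditions at $T$, are Fontaine--Laffaille above $\ell$, and are minimally ramified elsewhere. The last two conditions are formally smooth \cite[\S2.4]{CHT08}; at an inert place above $\ell$ this follows by taking fixed points of $c$. Since $S$ is linearly reductive, the problem has an $S$-equivariant hull $R$. Its versal lift $\rho$ takes $\Gal_F$ into $M_N(R)^S$. We index the weight spaces of $R$ so that the $(i,j)$ block of this algebra has entries in $R_{e_i-e_j}$.

\begin{lem}\label{gma}
The ring $R^S$ is topologically generated by traces, and $\rho(\Gal_F)$ spans $M_N(R)^S$ over $R^S$.
\end{lem}

\begin{proof}
Let $\fb$ be the closed algebra generated by $\rho(\Gal_F)$ and the traces. It is stable under the adjoint. Lift matrix units of $\bigoplus\End(\tau_{\pm i})$ to $\fb$ compatibly with the adjoint, and conjugate so that these units and the pairing are standard. The $(i,j)$ block of $\fb$ then consists of all matrices over a module $\fb_{ij}\subseteq R_{e_i-e_j}$, with $\fb_{ij}=\fb_{-j,-i}$ and $\fb_{ij}\fb_{jl}\subseteq\fb_{il}$. The ring $\fb_{ii}$ is generated by traces. The $\fb_{ij}$ generate $R$, because $R$ is a hull.

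Consider a monomial in them of weight $e_i-e_j\ne0$. It has a factor in some $\fb_{il}$, and the remaining product has weight $e_l-e_j$. In a monomial of weight zero, any factor lies in some $\fb_{il}$, and the rest has weight $e_l-e_i$. Induction on the length gives $\fb_{ij}=R_{e_i-e_j}$.
\end{proof}

The semisimple representation at a point of $\Spec R^S$ partitions $\pm I$ according to its constituents. We call this partition the \emph{type} of the point, and the set of points of a given type a \emph{stratum}. A type is \emph{polarized} if each part is stable under $i\mapsto-i$. Any totally odd polarized lift in characteristic zero has, after a ramified extension of coefficients, a self-dual lattice with semisimple reduction. So the lifts satisfying our local conditions define points of $R$.

Let $U$ be the Selmer group of $\fg$ with the strict condition at $T$, and let $W$ be the linear dual of the dual Selmer group of $\fg(1)$. We lift both to $\cO$, and put $B=\Lambda[[U^*]]$. For a summand $M$ of $\fg$, let $\chi(M)$ be the number of its negative weights over all embeddings of $F^+$, minus $\sum_{v|\infty}\dim M^{c_v}$. The Greenberg--Wiles formula gives, for every weight $\alpha$ of $S$,
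\begin{equation}\label{GW}
\dim U_\alpha-\dim W_\alpha=\dim H^0(\fg_\alpha)+\chi(\fg_\alpha)-|T|\dim\fg_\alpha .
\end{equation}
The weights of $\rb_I$ are distinct. So $\chi$ vanishes on the endomorphisms of a polarized summand, and equals $-md$ on the block diagonal endomorphisms of a pair of dual isotropic summands of dimension $m$. If $|I|=1$ and $N=2m$, then Proposition \ref{cusp}(ii) gives, for both roots $\alpha$,
\begin{equation}\label{balanced}
\chi(\fg_\alpha)=\frac{m^2d}{2}-\frac{m(m-1)d}{2}=\frac{md}{2}.
\end{equation}

\subsection{Taylor--Wiles primes}

Let $\overline R$ be the quotient of $R$ by the maximal ideal of $R^S$, and put $\fa=M_N(\overline R)^S$. This is a finite $k$-algebra. The image in $\fa$ of a regular element is a $k$-linear combination of its rank one eigenprojectors. Put $G_\infty=\Gal_{F(\zeta_{\ell^\infty})}$.

\begin{lem}\label{detect}
The regular elements of $G_\infty$ span $\fa$. For every nonzero class $\phi\in H^1(F^+,\fa^*(1))$ there are a regular $\gamma\in G_\infty$ and an eigenprojector $e$ of $\gamma$ with $\phi(\gamma)(e)\ne0$.
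\end{lem}

\begin{proof}
Let $\fb$ be any finite $k$-algebra spanned by an image of $G_\infty$, with simple modules among the $\tau_{\pm i}$. We claim that the regular elements span $\fb$. Otherwise a nonzero matrix coefficient of $\fb$ vanishes on them. The kernel of $\rb$ acts on $\fb$ through an $\ell$-group and preserves the set of regular elements, so we may take this coefficient to be a function on $\rb(G_\infty)$. This group has no nontrivial normal $\ell$-subgroup, so by \cite[Theorem A]{Gu99} there are no nonsplit extensions among the $\tau_{\pm i}$. The coefficient is thus a linear form on $\bigoplus\End(\tau_{\pm i})$. The regular elements of $\rb(\Gal_{F(\zeta_\ell)})$ have order prime to $\ell$, so they lie in $\rb(G_\infty)$. Lemma \ref{big} now gives a contradiction.

The group $G_\infty$ spans $\fa$. Otherwise, by Lemma \ref{gma}, some nonsplit extension between two distinct $\tau_{\pm i}$ would split on $G_\infty$, contrary to inflation-restriction. This proves the first statement.

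Suppose that $\phi(\gamma)(e)=0$ for all $\gamma$ and $e$. Consider the homomorphism $\gamma\mapsto(1+\phi(\gamma))\rho(\gamma)$ from $G_\infty$ to the units of the square-zero extension $\fa\oplus\fa^*$, and let $\fb$ be its span. The linear form $(x,x')\mapsto x'(1)$ takes the value $\phi(\gamma)(\rho(\gamma))=0$ on regular elements, so it vanishes on $\fb$. The bimodule $\fb\cap\fa^*$ is therefore zero, and $\fb$ is the graph of a derivation $\partial:\fa\to\fa^*$.

Hence $\phi$ agrees on $G_\infty$ with $\partial(\rho(\gamma))\rho(\gamma)^{-1}$, which is a cocycle of $\Gal_F$ with values in the untwisted module $\fa^*$. So $\Gal_F$ acts on the class of $\phi$ in $H^1(G_\infty,\fa^*)$ both trivially and through $\overline\varepsilon^{-1}$, and that class is zero. Also $\Gal_F$ acts trivially on $(\fa^*)^{G_\infty}$, because $G_\infty$ spans $\fa$. So the Tate twist of this module has no cohomology for $\Gal_F/G_\infty$, and $\phi=0$.
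\end{proof}

Choose a finite family $Q$ of pairs $(\gamma_w,e_w)$ as in the lemma that detects every nonzero class of the dual Selmer group of $\fa^*(1)$. Enlarge it so that it contains $Nd$ disjoint subfamilies whose $e_w$ each span $\fa$.

For $j\ge1$ choose a set $Q_j$ of degree one places of $F$, indexed by $Q$ and with distinct residue characteristics. We require that $q_w\equiv1\bmod\ell^j$, and that $\mathrm{Frob}_w$ agree with $\gamma_w$ on $\fa$ and on the dual Selmer cocycles. At $w$ we allow ramification on the eigenline of $e_w$ only. This gives a hull $R_j$, which is an algebra over $\cO_\infty=\cO[[s_w:w\in Q]]$. A generator of tame inertia at $w$ acts by $1+s_we_w$, where we keep the name $e_w$ for the lifted projector.

By obstruction theory \cite[\S2.2]{CHT08}, $R_j$ is the quotient of $B[[s]]$ by the relations of the group ring of the diamond operators and by the components of some $f_j\in(W\otimes B[[s]])^S$. Here we have set the framing variables at $T$ equal to $1$. They are free variables and are among the generators over $\Lambda$, because $\rb_I$ is trivial at $T$.

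Following \cite{Sc18}, we take limits along a nonprincipal ultrafilter. Let $f=\lim f_j$ and $R_\infty=B[[s]]/(f)$. The versal lifts give a representation $\rho$ of the ultrapower of $\Gal_F$ over $R_\infty$. Lemma \ref{gma} holds for it, and $R_\infty/(s)=R$.

\begin{prop}\label{structure}
After adjoining invariant power series variables to $R_\infty$, there is an $S$-equivariant isomorphism
$$R_\infty[[t]]\simeq B[[a_1,\dots,a_g]]/(\Phi),\qquad \Phi=f^0+a_1\mu_1+\dots+a_g\mu_g,$$
where $\mu_1,\dots,\mu_g$ generate the $B^S$-module $(W\otimes B)^S$, and $f^0=f|_{s=0}$ has no constant or linear term modulo the maximal ideal of $\Lambda$.
\end{prop}

\begin{proof}
Put $U^+=U\oplus\fg^T$. Differentiating $f$ along $U$, along the conjugation action on $\Lambda$ and along the $s_w$ gives a map
$$(U^+\otimes\overline R)^S\oplus k^Q\longrightarrow(W\otimes\overline R)^S .$$
For almost all $j$ in the sense of the ultrafilter, its kernel is the space of invariant $\Lambda$-derivations from the $T$-framed version of $R_j$ to $\overline R$. This is a framed Selmer group with coefficients in $\fa$.

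By the Greenberg--Wiles formula its dimension is the sum of $|Q|$, the dimension of the dual Selmer group, and a term that is additive in the coefficient module. The additivity uses the smoothness of the local conditions and the vanishing of $H^0(\fa^*(1))$. The dual Selmer group is zero by the choice of $Q$. Filtering $\overline R$ and using \eqref{GW}, we find that the additive term is $\dim(U^+\otimes\overline R)^S-\dim(W\otimes\overline R)^S$. So the map is surjective.

By Nakayama's lemma, $(W\otimes B)^S$ is generated by three kinds of elements: the $\partial f/\partial s_w|_{s=0}$, derivatives of $f^0$ along finitely many elements of $(U^+\otimes B)^S$, and products $Mf^0$ for finitely many $M\in(\End(W)\otimes B)^S$. Introduce a variable $t$ for each generator of the last two kinds. For the second kind, apply to $f$ the corresponding translation of $U$ and conjugation of $\Lambda$, scaled by $t$. For the third, multiply $f$ by $1+tM$.

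The resulting equation $\Phi$ defines a ring isomorphic to $R_\infty[[t]]$, and the coefficients $\mu_i$ of its linear terms in $(s,t)$ generate $(W\otimes B)^S$. Expressing the higher terms through the $\mu_i$ gives $\Phi=f^0+\sum a_i\mu_i$. The $a_i$ agree with the variables $(s,t)$ to first order, so they are coordinates over $B$.
\end{proof}

\subsection{Irreducible components}

\begin{prop}\label{geometry}
Suppose that $\dim U_\alpha\ge3$ for every root $\alpha$.
\begin{enumerate}[(i)]
\item Let $T=\emptyset$. Each stratum of $\Spec R_\infty^S$ of polarized type is irreducible of dimension $\dim\cO_\infty$, and the others have smaller dimension. The ring $R_\infty^S$ is regular at the points where $\rho$ is irreducible.
\item Let $T=\emptyset$ and $|I|\ge2$. Let $C$ be the closure of the locus where $\rho$ is irreducible. There is a point of $C$ of characteristic zero, of polarized type with two parts, whose local ring $D$ is a discrete valuation ring. There is an extension $D'/D$ of ramification index $2$, which is an $R_\infty$-algebra, such that the entries of each of the two off-diagonal blocks of $\rho$ generate the maximal ideal of $D'$.
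\item Let $|I|=1$ and $\dim U_\alpha>\dim W_\alpha$ for both roots. Then $\rho$ is irreducible on a dense subset of $\Spec R_\infty^S$. Each component has dimension $\dim\cO_\infty$, and has a point of characteristic $\ell$ lying on no other component. If $\Lambda$ is irreducible, there is only one component.
\item Let $|I|=1$, $T=\emptyset$ and $N=2m$. The reducible locus has a unique generic point $\mathfrak{z}$, of characteristic zero and height $md-1$. At $\mathfrak{z}$, each of the two modules $R_{\infty,\alpha}$ is generated by $md/2$ elements.
\end{enumerate}
\end{prop}

The variables $t$ do not affect these statements, so we work with the equation $\Phi$. We write points as pairs $(y,a)$, with $y$ a point of $B$. We first construct some curves.

\begin{lem}\label{line}
Let $(y,a)$ be a zero of $\Phi$ with values in a complete discrete valuation ring $\cO'$. For each root $\alpha$ let $u_\alpha$ be a linear form on $U_\alpha\otimes\cO'$ that vanishes at $y$, and let $u_\alpha(\eta_\alpha)=1$. Put $\eta=\sum\eta_\alpha$. Then $\Phi$ has a zero $(y+x\eta,a(x))$ with values in $\cO'[[x]]$, whose reduction modulo the maximal ideal of $\cO'$ does not depend on $(y,a)$. If the derivative of $\Phi$ along $\eta$ vanishes at $(y,a)$, then $a(0)=a$.
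\end{lem}

\begin{proof}
Write $\Phi(y+x\eta,a)=xg(x)$. The constant term of $g$ is that derivative, and it lies in the maximal ideal. Decompose $g=g_0+\sum g_\alpha$ according to the weights of $W$. The modules $W_0\otimes1$ and $W_\alpha\otimes u_\alpha$ lie in the span of the $\mu_i$. Using fixed expressions for their bases, change $a$ so as to subtract $xg_0+\sum g_\alpha u_\alpha$ from $\Phi$. Since $u_\alpha(y+x\eta)=x$, this gives the required zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{geometry}]
Consider a point of $\Spec R_\infty$ where $\rho$ is irreducible. By Lemma \ref{gma}, every root is the weight of a function in $B$ that does not vanish there. So the $\mu_i$ span $W$, and the projection to $\Spec B$ is a regular morphism near the point. By \eqref{GW}, the image of this locus in $\Spec R_\infty^S$ has pure dimension $\dim\cO_\infty$. Over it the torus $S/\{\pm1\}$ acts freely, so components and regularity can be studied in $\Spec R_\infty$.

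Let $C_1,C_2$ be components of the irreducible locus over the same component of $\Lambda$. Choose points $(y_i,a_i)\in C_i$ with values in a finite extension $\cO'$ of $\cO$, above regular points of $\Lambda_{\mathrm{red}}[1/\ell]$. As $\dim U_\alpha\ge3$, there are primitive forms $u_\alpha$ that vanish at both $y_i$. Apply Lemma \ref{line} to both points with the same $\eta$.

The equation is affine linear in $a$, so $(y_i,a_i(0))$ is joined to $(y_i,a_i)$ by a segment of zeros. Both points lie on a single component. Hence the $i$th curve lies in $C_i$. The two curves have the same reduction. Its generic point $P$ lies over the closed point of $\Lambda$, and $\rho$ is irreducible at $P$ because $u_\alpha=x$ for all $\alpha$.

Each component of $\Lambda$ is geometrically unibranch at the closed point, and regular morphisms preserve this. So $C_1=C_2$. By going down from $P$, the component $C_1$ has a point above each generic point of the special fibre of its component of $\Lambda$. Such a point lies on no other component. The irreducible locus is nonempty, as we see by applying the lemma to a zero at which all variables of nonzero weight vanish.

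(i) For a given type, let $S'$ be the common kernel of the roots $e_i-e_j$ with $i,j$ in the same part. The stratum is the image of an open subset of the fixed locus of $S'$. This fixed locus has a presentation of the same shape, with $U^{S'}$ and $W^{S'}$. The first paragraph shows that a nonempty stratum has dimension
$$\dim\cO_\infty+\chi(\fg^{S'})+\dim S'.$$
A polarized part contributes $0$ to the last two terms, and a pair of dual parts of dimension $m$ contributes $1-md$. The rest of the argument above gives irreducibility and nonemptiness.

(ii) Take a polarized type with two parts, and call a root \emph{odd} if it is nontrivial on $S'$. Along the fixed locus, the derivative of $\Phi$ gives a matrix $J:U^{\mathrm{odd}}\to W^{\mathrm{odd}}$, which is square by \eqref{GW}. Start with an $\cO'$-point of this type. The terms $W_\alpha\otimes U_\alpha^*$ with $\alpha$ odd vanish there, so we may change their coefficients to arrange that $J$ kills a vector whose weight components are all primitive.

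At this point any difference of odd roots is the weight of a nonvanishing function. So, by varying $a$, the entries of $J$ can be varied independently along the fixed locus. Hence nearby there is a divisor of the fixed locus on which $J$ has corank one and $\det J$ has a simple zero.

At its generic point we can eliminate all equations but one, and all odd variables but one, say $x$. The remaining equation is odd, so it has the form $x(z+x^2z')=0$, where $z$ is a uniformizer on the fixed locus. Let $D'$ be the local ring of the branch $z+x^2z'=0$. It has uniformizer $x$, and the functions of each odd weight generate $(x)$. So $\rho$ is irreducible at its generic point, and the branch lies over $C$. The group $S'$ acts by $x\mapsto\pm x$, and $S/S'$ acts freely on the quotient. This gives $D$ and the ramification index.

(iii) It remains to prove density. A reducible point with values in a discrete valuation ring lifts to a point at which all functions of nonzero weight vanish. There the derivative $U_\alpha\to W_\alpha$ kills a primitive vector $\eta_\alpha$. Lemma \ref{line} gives a generically irreducible curve through the point.

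(iv) The fixed locus of $S$ is formally smooth over $\cO$, and its codimension was computed in (i). On it the entries of the two derivatives $U_\alpha\to W_\alpha$ vary independently, so they are surjective at $\mathfrak{z}$. Their kernels have dimension $md/2$ by \eqref{GW} and \eqref{balanced}. Apply Nakayama's lemma.
\end{proof}

\section{Proof of the Main Theorem}

\subsection{Patched cohomology}

Take one of the three unitary groups in $N$ variables, with the weight of $\rb_I$, and let $\fm$ correspond to $\rb_I$. We suppress the Tate twist that normalizes the multiplier. We choose the following levels.
\begin{itemize}
\item At $T$, which is nonempty only for the definite group, we take the Iwahori subgroup with the characters $\chi_{v,i}$.
\item At $\Sigma_\psi$ we take the Siegel parahoric with the Teichm\"uller lift of $\psi\circ\det$.
\item At $\Sigma$ we take the parahoric whose partition is conjugate to the Jordan type of tame inertia on $\rb_I$.
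\end{itemize}
The last two cases arise only over $F$ itself, since over admissible extensions we shall arrange that $\rb_I$ is unramified away from $\ell$. A generic Iwahori-spherical representation has a vector fixed by the last group exactly when its monodromy is dominated by that Jordan type. So the Galois representations that occur satisfy the conditions of Section 4.

Assume that $H_c^*=H^*$ at $\fm$, which is automatic except for the quasi-split group. By (U2) the localized cohomology is then a free $\cO$-module $H_0$ in the middle degree. At the places of $Q_j$ pass to level $\Gamma_1(w)$, with the $\ell$-part of the diamond operators, and localize at the chosen eigenvalues. As in \cite[\S3.2]{CHT08} and \cite[\S6.5]{ACC23}, the result is free over the group ring of the diamond operators, with coinvariants $H_0$. By Lemma \ref{gma}, $R_j^S$ acts on it.

The limit is an $R_\infty^S$-module $H_\infty$, finite free over $\cO_\infty$, with $H_\infty/(s)=H_0$. Every component of its support has dimension $\dim\cO_\infty$ and maps onto $\Spec\cO_\infty$.

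In the two Shimura cases, the ultrapower $\Gamma$ of $\Gal_{\widetilde F}$ acts on $H_\infty$, and (U3) passes to the limit. For the compact group at level one there is also a duality
\begin{equation}\label{dual}
H_\infty^c\simeq\mathrm{Hom}_{\cO_\infty}(H_\infty,\cO_\infty)\otimes(\text{a character of }\Gamma),
\end{equation}
linear over $R_\infty^S$. Indeed, composing the action of $F$ on the abelian varieties with $c$ identifies the Shimura variety with its complex conjugate. This acts on the group at split places by inverse transpose. Compose it with Poincar\'e duality and with the Atkin--Lehner elements $\mathrm{diag}(1,\dots,1,\varpi_w)$ at $Q_j$. We obtain a perfect pairing for which the Hecke and diamond operators are self-adjoint.

\begin{lem}\label{monodromy}
Let $\fp$ be a point of the support of $H_\infty$, of characteristic zero and height less than $Nd$.
\begin{enumerate}[(i)]
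\item At $\fp$, the algebra generated by $\Gamma$ on $\cR(\rho)$ contains the Lie algebra action of $M_N(R_\infty)^S$ on each tensor factor.
\item If $\fp$ is a generic point at which $\rho$ is irreducible, then $H_{\infty,\fp}$ is a direct sum of copies of $\nu\otimes\cR(\rho)$.
\end{enumerate}
\end{lem}

\begin{proof}
Fewer than $Nd$ of the elements $1+s_w$ are roots of unity at $\fp$. So one of our spanning subfamilies of $Q$ contains no such $w$. Its projectors $e_w$ generate $M_N(R_\infty)^S$, by Nakayama's lemma. The places of $Q_j$ have degree one and distinct residue characteristics. So for each $v$ there is an inertia element of $\Gamma$ that acts by $1+s_we_w$ on $\rho^v$ and trivially on the other conjugates. This proves (i).

For (ii) we argue as in \cite[\S3]{Ne18}. The same elements show that $\Gamma$ is Zariski dense in $\prod_v\GL(\rho^v)$. Let $\mathbf{G}$ be the algebraic group generated by the scalars and by $\Gamma$ acting on $(\nu\otimes\cR(\rho))\oplus H_{\infty,\fp}$. Each element acts on the second summand as a root of its characteristic polynomial on the first. So the kernel of the action on the first is unipotent, and the weights of the second are among those of the first. As $\cR$ is minuscule, the second summand is a multiple of the first under a Levi subgroup.

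The Lie algebra of the kernel is then contained in a multiple of $\End(\cR)$. If it is nonzero, it has a nonzero vector $X$ of weight zero. For a general element $g$ of the maximal torus, $g\exp X$ is not semisimple, yet it satisfies a separable polynomial. So the kernel is trivial.
\end{proof}

\subsection{Separating the constituents}

\begin{prop}\label{split}
An automorphic set $I$ with $|I|\ge2$ is a disjoint union of smaller automorphic sets.
\end{prop}

\begin{proof}
Suppose not. Then every isobaric sum lifting $\rb_I$ that we meet below is cuspidal.

We first remove the ramification, as in \cite{SW01}. After an admissible base change, an automorphic lift is Iwahori-spherical, and its ramified places are split with $q_v\equiv1\bmod\ell$. On the definite group it is congruent to a form whose types at these places are given by distinct characters of order dividing $\ell$. That form becomes unramified after another base change. So there is an everywhere unramified automorphic lift over some admissible field. If there is an irreducible one, we choose it, and we choose later base changes so that it stays irreducible.

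Next we arrange that $\dim U_\alpha\ge3$ for all roots. Relax the Selmer conditions at many split places where $\rb_I$ and $\overline\varepsilon$ are trivial. By the Greenberg--Wiles formula this makes each of the Selmer groups as large as we wish. The new classes become unramified over an admissible extension with ramification index $\ell$ at those places. They remain independent, because $\fg_\alpha$ has no invariants over it. The same argument for the scalars in $\fg$ gives an everywhere unramified character $\theta$ of order $\ell$ with $\theta\theta^c=1$.

Now form $H_\infty$ for the compact group, with $T=\emptyset$. It is nonzero by (U1). By Proposition \ref{geometry}(i), its support is a union of closures of polarized strata.

Suppose that one of these has at least two parts. Twisting the first part by $\theta$ is an automorphism of the locus where $\rho$ decomposes accordingly, at each finite level and hence in the limit. It fixes the $s_w$ and preserves the stratum. The closure of the stratum has a point of characteristic zero with $s=0$. We obtain two eigensystems in $H_0[1/\ell]$, with Galois representations $r_1\oplus r_2$ and $(r_1\otimes\theta)\oplus r_2$.

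Both are cuspidal, and they have the same base change to the cyclic extension cut out by $\theta$. By \cite[Chapter 3, Theorem 3.1]{AC89} they differ by a twist by some $\theta^j$. The reductions of $r_1$ and $r_2$ have no common constituent, so $r_1\otimes\theta\simeq r_1\otimes\theta^j$ and $r_2\simeq r_2\otimes\theta^j$. Taking determinants gives $j\equiv1$ and $j\equiv0\bmod\ell$, a contradiction.

So the support is the component $C$ of Proposition \ref{geometry}(ii). Irreducibility is detected by a polynomial in traces, so some form of level $Q_j$ has irreducible Galois representation. A base change makes this form unramified. Hence the lift that we chose above is irreducible. At the corresponding point $R_\infty^S$ is regular, so $H_\infty$ is locally free there. Its rank is at most $N^2$, by (U1) and the semisimplicity of the Hecke action on $H_0[1/\ell]$. By Lemma \ref{monodromy}(ii), the generic fibre of $H_\infty$ is $\nu\otimes\rho^{v_1}\otimes\rho^{v_2}$, where $v_1,v_2$ are the two noncompact places.

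Let $D\subseteq D'$ be as in Proposition \ref{geometry}(ii), let $x$ be a uniformizer of $D'$, and let $H$ be the localization of $H_\infty$. It is a free $D$-module, and it is self-dual by \eqref{dual}, since $D$ is Gorenstein. By Lemma \ref{monodromy}(i), two commuting copies of $M_N(R_\infty)^S$ act on $H$. Their block idempotents give four idempotents $\epsilon_{ij}$.

The lattice $M=D'^N\otimes D'^N$ is self-dual for the product of the polarizations, and we can write
$$H\otimes_DD'=\bigoplus_{i,j}x^{n_{ij}}\epsilon_{ij}M .$$
The dual of this lattice is $\bigoplus x^{-n_{ij}}\epsilon_{ij}M$. The generic representation is irreducible and has no self-twist, so the two pairings are proportional. Therefore all the $n_{ij}$ are equal.

Now take an element of $M_N(R_\infty)^S$ supported in an off-diagonal block, whose entries generate $(x)$. It defines an endomorphism of the $D$-module $H$ that over $D'$ is divisible by $x$ but not by $x^2$. This is impossible, since $D'/D$ has ramification index $2$.
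\end{proof}

It follows that every singleton $\{i\}$ is automorphic. From now on $I=\{i\}$ and $m=\dim\sigma_i$.

\subsection{Descent to $F$}

We use the methods of Taylor \cite{Ta08} and of Khare and Wintenberger \cite{KW09}.

\begin{prop}\label{descent}
The representation $\rb_I$ has a minimally ramified automorphic lift over $F$.
\end{prop}

\begin{proof}
Choose an admissible $F'$ and a set $T$ as in Section 4, containing the places above $\Sigma$, such that some automorphic lift is Iwahori-spherical at $T$ and unramified elsewhere. Pass to a further extension of big prime degree in which the places of $T$ are inert. By \eqref{GW} and \eqref{balanced}, we then have $\dim U_\alpha\ge\dim W_\alpha+3$.

Patch on the definite group for trivial and for distinct characters $\chi_{v,i}$, with the same sets $Q_j$. The two rings and the two modules agree modulo $\varpi$, and the modules are nonzero. By Proposition \ref{geometry}(iii), the module for distinct characters has full support. So the support of the other module contains the special fibre. It is a union of components, so by the same proposition it is everything. Thus the ring $R_{F'}^S$ for trivial characters is finite over $\cO$, and all its points of characteristic zero come from automorphic forms.

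Let $R_F$ be the hull over $F$ with $T=\emptyset$. Restriction makes $R_F^S$ a finite algebra over $R_{F'}^S$. Indeed, above the closed point all eigenvalues of $\rho$ are roots of unity, and $R_F^S$ is generated by traces. On the other hand, Proposition \ref{geometry}(i) applies over $F$, because $md/2\ge4$. Setting $s=0$ gives $\dim R_F^S\ge1$. So there is a minimally ramified lift $r$ over $F$ in characteristic zero, and $r|_{\Gal_{F'}}$ comes from an automorphic form.

This restriction is irreducible. A proper subrepresentation would have the weights of $\tau_i$ or $\tau_{-i}$. By Proposition \ref{cusp}(ii), its determinant would be an algebraic character whose weights are not pure, which cannot happen. So $r$ is automorphic by solvable descent \cite[Lemma 2.2.2]{BLGGT14}.
\end{proof}

\subsection{Return to the boundary}

\begin{prop}\label{boundary}
The boundary cohomology of the quasi-split group $U(m,m)$ over $F$, with the level and weight of Section 5.1, is nonzero at $\fm$.
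\end{prop}

\begin{proof}
Suppose that it vanishes. Then $H_\infty$ is defined, and it is nonzero by Proposition \ref{descent} and (U1). By Proposition \ref{geometry}(iii) it has full support. Put $b=md/2$, so that $b\ge4$. Let $A$ be the local ring of $R_\infty^S$ at the point $\mathfrak{z}$ of Proposition \ref{geometry}(iv), and let $H$ be the localization of $H_\infty$. Then
$$\operatorname{depth}H=\dim A=2b-1.$$
Let $x_1,\dots,x_b$ and $y_1,\dots,y_b$ generate the modules of functions of the two root weights. The products $x_iy_j$ lie in the maximal ideal of $A$.

Let $\mathfrak{A}$ be the localization at $\mathfrak{z}$ of $\End(\cR(R_\infty^N))^S$. On the punctured spectrum of $A$ the representation $\rho$ is irreducible. There $\mathfrak{A}$ is locally a matrix algebra, and it is generated by $\Gamma$, by Lemma \ref{monodromy}(i). By Lemma \ref{monodromy}(ii) it acts on $H$ there. Since $H$ has depth at least $2$, this action extends to an action of $\mathfrak{A}$ on $H$.

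The weights of $S=\mathbb{G}_m$ on $\cR=\bigotimes_v\wedge^m$ are the integers $2j-md$ with $0\le j\le2b$. Choose a basis vector of each weight, and let $H_{(j)}$ be the image in $H$ of the corresponding idempotent of $\mathfrak{A}$. Each $H_{(j)}$ is nonzero of depth $2b-1$. Through the matrix units, the $x_i$ map $H_{(j)}$ to $H_{(j+1)}$ and the $y_i$ map $H_{(j+1)}$ to $H_{(j)}$. The Koszul complex
$$0\to H_{(0)}\to H_{(1)}^{\oplus b}\to\dots\to H_{(b-1)}^{\oplus b}\to H_{(b)}\to0$$
of $x_1,\dots,x_b$ is exact on the punctured spectrum, where the $x_i$ generate an invertible module.

Its length $b$ is less than $2b-1$. By the acyclicity lemma it is a resolution of its last cokernel, which therefore has positive depth if it is nonzero. That cokernel has finite length, so it is zero. Thus $H_{(b)}=\sum x_iH_{(b-1)}$. The Koszul complex of the $y_i$, running from $H_{(2b-1)}$ to $H_{(b-1)}$, gives in the same way $H_{(b-1)}=\sum y_jH_{(b)}$. By Nakayama's lemma $H_{(b)}=0$, a contradiction.
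\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\ell$ be large and fix $i$. The two constituents of $\rb_{\{i\}}$ have dimension $m$. So only the Siegel stratum contributes to the boundary cohomology in Proposition \ref{boundary}, as in the proof of \cite[Theorem 2.4.2]{ACC23}. By the Leray spectral sequence, $\tau_i$ or $\tau_{-i}$ is attached, up to a bounded Tate twist, to a class in the cohomology of $\GL_m/F$ modulo $\varpi$. The coefficients are the reduction of an algebraic representation of bounded weight. The level is parahoric at $\Sigma$ and hyperspecial outside $\Sigma$, $\Sigma_\psi$ and $\Sigma_\psi^c$.

At $v\in\Sigma_\psi$ the level is a parahoric of some type $(a,m-a)$, with the character $\psi\circ\det$ on the first block. At $v^c$ it has the complementary type. The central character is $\psi^a$ on $\cO_{F_v}^\times$, and it corresponds to the determinant of the Galois representation. By Proposition \ref{cusp}(i), $a=m$ in the case of $\tau_i$ and $a=0$ in the case of $\tau_{-i}$. So twisting back by $\psi$ or $\psi^c$ removes these places from the level.

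Hence a bounded Tate twist of $\sigma_i$ or of $\sigma_i^{c\vee}$ occurs in the cohomology of $\GL_m/F$ for one of finitely many levels and weights, independent of $\lambda$. For large $\ell$ the integral cohomology at these levels and weights is torsion free, so the eigensystem lifts to characteristic zero. By \cite{Fr98}, $\sigma_i$ is then the reduction of the Galois representation of an isobaric automorphic representation $\pi_i$ of $\GL_m(\mathbb{A}_F)$, taken from a finite set independent of $\lambda$.

If $h\ge2$ for infinitely many $\lambda$, one isobaric sum $\pi_1\boxplus\dots\boxplus\pi_h$, suitably normalized, is congruent to $\pi$ modulo infinitely many primes. It then has the Satake parameters of $\pi$ at almost all places, contrary to \cite{JS81}. So $h=1$ for large $\ell$, and Lemma \ref{big} shows that $\rhob_\lambda$ is irreducible on $\Gal_L\subseteq\Gal_{K'}$.
\end{proof}

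\section{Applications}

\subsection{Semistable representations}

We prove Corollary \ref{semistable}. The field cut out by the component group of the monodromy group of $\rho_\lambda$ does not depend on $\lambda$. Given a prime $p$, choose $\lambda\nmid p$. Inertia at $p$ acts unipotently \cite{Va24}, so its image lies in the identity component. The field is therefore unramified at every prime, and it equals $\mathbb{Q}$ by Minkowski's theorem. So Theorem \ref{main} applies.

\subsection{Large images}

We prove Corollary \ref{larsen}. Let $L$ be as in Theorem \ref{envelope} for $\{\rho_\ell\}_\ell$, enlarged so that the monodromy groups over $L$ are connected. Theorem \ref{envelope} gives hypotheses (a)--(f) of \cite[Theorem 1.5]{HL20} for $\rho_\ell(\Gal_L)$. That theorem yields the conclusion over $L$, and hence over $K$, once we know that $\rho_\ell|_{\Gal_L}$ and its semisimple reduction have commutants of the same dimension.

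Over $\overline{\mathbb{Q}}_\ell$, the representation $\rho_\ell|_{\Gal_L}$ is a sum indexed by the embeddings of $E$. For large $\ell$ all the summands and their reductions are irreducible, by Theorem \ref{main}. The field generated by the coefficients of the Frobenius polynomials over $L$ is generated by finitely many of them. So for large $\ell$, two summands are isomorphic exactly when their reductions are. The dimensions therefore agree.

\subsection{Inverse Galois result}

We prove Corollary \ref{inverse}. Dai \cite[\S5.2]{Dai26} considers eleven level one representations of $\GL_7(\mathbb{A}_{\mathbb{Q}})$ found by Chenevier \cite{Ch19}. He shows that their normalized compatible systems are $\mathbb{Q}$-rational, take values in $G_2$, and have monodromy group $G_2$ at some prime. By Corollary \ref{semistable} and \cite[Lemma 3.1]{Dai26}, the monodromy group is $G_2$ for all large $\ell$. By Corollary \ref{larsen}, each residual image is then $G_2(\mathbb{F}_\ell)$.

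The eleven residual representations are unramified outside $\ell$ and are pairwise nonisomorphic for large $\ell$. The group $G_2(\mathbb{F}_\ell)$ is simple and has no outer automorphism for $\ell>3$. So, as in \cite{Dai26}, Goursat's lemma shows that the product of any $m$ of them is surjective.

\end{document}
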